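\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\title[Cohomology growth in every positive characteristic]
{Cohomology growth of arithmetic hyperbolic $3$-manifolds in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
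\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ip}{\mathfrak{p}}
\newcommand{\Il}{\mathfrak{l}}
\newcommand{\LG}{\mathfrak{g}}
\newcommand{\LW}{\mathfrak{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dih}{\mathrm{dih}}

\begin{document}

\begin{abstract}
Let $p$ and $\ell$ be any two distinct primes. We show that every arithmetic hyperbolic $3$-manifold has a finite cover whose first mod-$\ell$ Betti number grows in the $p$-adic congruence tower at least like $\vol^{2/3-1/(3d)}$, where $d$ is the degree of the invariant trace field. No automorphism of order $\ell$ and no condition on the field is needed. The proof rests on an exact formula for the quotient of the analytic torsions of a Vign\'eras pair. It is a numerical analogue, for torsion, of the Labesse--Langlands formula, and it produces dihedral Hecke eigenclasses in every positive characteristic.
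\end{abstract}

\maketitle

\section{Introduction}

How fast does the cohomology of an arithmetic group grow along its congruence subgroups of level $p^n$? With coefficients in $\bbQ$ or $\bbF_p$ this question can be approached with Iwasawa algebras, as in the work of Calegari--Emerton \cite{CE09,CE11} and Bergeron--Linnell--L\"uck--Sauer \cite{BLLS}. For coefficients in $\bbF_\ell$ with $\ell\neq p$ no such theory is available. Kionke \cite{Kionke} obtained polynomial lower bounds from Smith theory, provided that a finite $\ell$-group of automorphisms acts. A given semi-simple group over a number field has automorphisms of order $\ell$ for only finitely many $\ell$. Kionke asked whether the growth is really tied to these primes, and he expected it to be present with rational coefficients already.

In this article we show that, for arithmetic hyperbolic $3$-manifolds, polynomial growth occurs for \emph{every} prime $\ell$. The exponent is more than twice the one which Smith theory gives for an inner involution.

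\subsection{The main result}
Let $F$ be a number field of degree $d$ with exactly one complex place. Let $B$ be a quaternion division algebra over $F$ which ramifies at all real places. We fix a maximal order $\cO_B$ and write $\cO_B^1$ for its group of elements of reduced norm one. Up to commensurability, the groups $\cO_B^1$ give all cocompact arithmetic lattices in $\PGL_2(\bbC)$; see \cite{MR}.

Let $\Sigma$ be a non-empty set of places of $F$ above $p$. Put $e_v=[F_v:\bbQ_p]$ and $e=\sum_{v\in\Sigma}e_v$. For $n\geq 2$ we define
\begin{equation*}
 P_{v,n}=\{x\in\cO_{B,v}^1 \mid x\equiv 1 \bmod p^n\},\qquad P_n=\prod_{v\in\Sigma}P_{v,n},\qquad P=P_2 .
\end{equation*}
The group $P$ is a uniform pro-$p$ group of dimension $3e$. Every finite index subgroup $\Gamma\subseteq\cO_B^1$ gives a $p$-adic analytic tower $\Gamma_n=\Gamma\cap P_n$. If $\Sigma$ consists of all places above $p$, then $e=d\geq2$ and this is the usual tower of level $p^n$.

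\begin{theorem}\label{thm:main}
Let $p$ and $\ell$ be distinct primes and assume $e\geq 2$. There is a congruence subgroup $\Gamma^*\subseteq\cO_B^1$ such that every finite index subgroup $\Gamma\subseteq\Gamma^*$ satisfies
\begin{equation*}
 \dim_{\bbF_\ell}H^1(\Gamma_n,\bbF_\ell)\;\gg\; p^{(2e-1)n}\;\gg\;[\Gamma:\Gamma_n]^{\frac23-\frac1{3e}}
\end{equation*}
as $n$ tends to infinity.
\end{theorem}

Here is an outline of the argument; the proof is in Section~\ref{sec:proof}. A quadratic extension $E/F$ divides a suitable adelic quotient into two halves $X^+$ and $X^-$. If closed geodesics are counted with sign $+$ on $X^+$ and sign $-$ on $X^-$, then all of them cancel except those which come from the powers of one unit $\eps$ of $E$. These geodesics take the place of the fixed point set in Smith theory. They are circles, so their Euler characteristic vanishes. Their torsion, however, has the form $1-\text{holonomy}$, and by a choice of level we make it divisible by $\ell$. This divisibility survives if we twist by a character of the $p$-adic torus which is trivial on $\eps$. There are about $p^{(e-1)n}$ such characters of level $p^n$. Each of them forces a representation of $P$ of dimension $\gg p^{en}$ into the mod-$\ell$ cohomology.

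\subsection{Analytic torsion and dihedral classes}\label{sec:introtorsion}
Let $G$ be the algebraic $F$-group $B^\times/F^\times$ and let $\nu$ denote the reduced norm. Let $K=\prod_vK_v$ be a compact open subgroup of $G(\bbA_f)$ which is neat in the sense of Section~\ref{sec:notation}. Then
\begin{equation*}
 X_K=G(F)\backslash\bigl(\bbH^3\times G(\bbA_f)/K\bigr)
\end{equation*}
is a finite union of closed oriented hyperbolic $3$-manifolds.

Let $E\subset B$ be a quadratic extension of $F$, with quadratic idele class character $\eta$. We also write $\eta$ for the character $\eta\circ\nu$ of $G(\bbA_f)$. It is non-trivial, and it is trivial on $G(F)$ because reduced norms are totally positive. We always assume that $\eta$ is trivial on $K$. Then $X_K=X_K^+\sqcup X_K^-$ according to the value of $\eta$. Pairs of this kind go back to Vign\'eras \cite{Vigneras}.

The field $E$ is totally imaginary, and its units of relative norm one form a group of rank one. In Section~\ref{sec:notation} we fix a generator $\eps$ of a subgroup of finite index. Choose embeddings $y\mapsto y_i$ of $E$ into $\bbC$, for $1\leq i\leq d$, which extend the $d$ embeddings of $F$. We number them so that the first two are non-real on $F$ and $y_2=\overline{y_1}$. Then $|\eps_i|=1$ for $i\geq3$, and we may assume $|\eps_1|>1$. For $s\in\{\pm1\}^d$ put $\eps^s=\prod_i\eps_i^{s_i}$ and $\sgn(s)=\prod_is_i$. We call $E$ \emph{generic} if no $\eps^s$ is a root of unity. We define
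\begin{equation}\label{eq:R}
 R(z)=\frac{z+z^{-1}-\eps_1\eps_2^{-1}-\eps_1^{-1}\eps_2}{z+z^{-1}-\eps_1\eps_2-\eps_1^{-1}\eps_2^{-1}}
 =\prod_{s_1,s_2=\pm1}\bigl(1-z\eps_1^{s_1}\eps_2^{s_2}\bigr)^{-s_1s_2}.
\end{equation}

A representation $\sigma$ of $K$ defines a flat unitary bundle on $X_K$. We normalize the analytic torsion, in terms of the Laplacians on functions and on $1$-forms, by
\begin{equation*}
 \tau=({\det}'\Delta_1)^{1/2}\,({\det}'\Delta_0)^{-3/2}.
\end{equation*}

\begin{theorem}\label{thm:torsion}
Assume that $E$ is generic. Then
\begin{equation*}
 \Bigl(\frac{\tau(X_K^+,\sigma)}{\tau(X_K^-,\sigma)}\Bigr)^2=\prod_z|R(z)|^{m_\sigma(z)} .
\end{equation*}
The product is finite, and each $z$ which occurs is of the form $\zeta\eps_3^{\pm1}\cdots\eps_d^{\pm1}$ with a root of unity $\zeta$. The exponents $m_\sigma(z)$ are integers. They are given by the formula \eqref{eq:nf} below, in terms of local orbital integrals of the character of $\sigma$.
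\end{theorem}

For a connected rational homology sphere $Y$ and trivial $\sigma$, the Cheeger--M\"uller theorem says $\tau(Y)=|H_1(Y,\bbZ)|/\vol(Y)$. All components of $X_K$ have the same volume, and the two halves have equally many. So if $b_1(X_K)=0$, then Theorem~\ref{thm:torsion} is a closed formula for $|H_1(X_K^+,\bbZ)|/|H_1(X_K^-,\bbZ)|$.

Let $S$ be a finite set of finite places which contains the bad ones (see Section~\ref{sec:notation}). For $v\notin S$ we have the Hecke operator $T_v$. If $H$ is a cohomology group with coefficients in a finite field, let $H_{\dih}$ be the largest subspace on which $T_v$ is nilpotent for all $v\notin S$ that are inert in $E$. The eigensystems in $H_{\dih}$ are those which are equal to their twist by $\eta$. Theorem~\ref{thm:main} will be deduced from the following result.

\begin{theorem}\label{thm:dihedral}
Let $\ell\neq p$ and $e\geq2$. Assume that $E$ is generic and that $K=K^\Sigma\times P$. Suppose there is an integer $j\geq1$ such that $\eps^j\in K$ and $\eps^{2j}-1$ is prime to $\ell$. Then there are a finite set $S$ and an open subgroup $J\subseteq K^\Sigma$, maximal outside $S$, such that
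\begin{equation*}
 \dim_{\bbF_\ell}H^1(X_{J\times P_n},\bbF_\ell)_{\dih}\gg p^{(2e-1)n}.
\end{equation*}
\end{theorem}

For fixed generic $E$ and fixed $K$, the hypothesis holds for all but finitely many $\ell$. Conversely, for every $\ell\neq p$ it holds for some $E$ and $K$ (Lemma~\ref{lem:exE}).

\subsection{Further comments}
For an inner involution of $B$, the fixed point group is a torus whose arithmetic subgroups have rank one. In this case \cite[Thm.~1]{Kionke} gives the exponent $\frac13-\frac1{3e}$, for $\ell=2$ only. Kionke and Schwermer \cite{KS} obtained the exponent $\frac12$ over $\bbQ$, when $F$ is quadratic over a totally real field and $B$ satisfies a descent condition. For such fields one expects base change to give the exponent $\frac23$. For a general $F$ and an odd prime $\ell\neq p$, we know of no earlier result which shows that the mod-$\ell$ Betti numbers in such a tower are unbounded.

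The cancellation between $X^+$ and $X^-$ is the endoscopy of Labesse and Langlands \cite{LL}. Its relevance to Vign\'eras pairs was pointed out by Rajan \cite{Rajan}. The work closest to ours is that of Bartel and Page \cite{BP}. They proved that the spectra, regulators and torsion homology of the two halves can differ only in the presence of self-twisted eigensystems. Proposition~\ref{prop:valuation} below adapts their argument. They asked for a torsion analogue of the full Labesse--Langlands formula. Theorem~\ref{thm:torsion} is such an analogue at the level of numbers, and Theorem~\ref{thm:dihedral} shows that the exceptional eigensystems do occur.

The idea of comparing torsion by combining a trace formula with the Cheeger--M\"uller theorem is due to Calegari and Venkatesh \cite{CV}. It was used for base change by Lipnowski \cite{Lipnowski} and by Bergeron and Lipnowski \cite{BL}. For classical modular forms, a link between dihedral congruences and the numbers $\eps^k-1$ appears in work of Hida \cite{Hida}.

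Like the comparison in \cite{CV}, ours does not separate Hecke eigensystems. We do not determine the eigenvalues of our classes at the places which split in $E$. In particular, we do not prove that a prescribed dihedral Galois representation is modular. The question about rational coefficients is discussed in Section~\ref{sec:rational}; we do not settle it.

\subsection{Notation and conventions}\label{sec:notation}
We write $\bbA_f$ for the finite adeles of $F$, and $T\subset G$ for the torus $E^\times/F^\times$. Elements of $B^\times$ and their images in $G$ get the same name, and $P$ is identified with its image in $\prod_{v\in\Sigma}G(F_v)$. Representations of profinite groups are continuous, complex and of finite dimension. We fix a valuation $\val$ on $\overline\bbQ\subset\bbC$ with $\val(\ell)=1$, and denote its prime by $\Il$. Constants implied by $\gg$ do not depend on $n$.

\begin{enumerate}
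\item Only finitely many classes in $F^\times/F^{\times2}$ have even valuation at every finite place. Choose a finite non-empty set $S_0$ of places, of residue characteristics greater than $2d+1$, such that none of these classes, except the trivial one, is a square at all $v\in S_0$. The set $S_0$ can be chosen disjoint from any given finite set; we take it disjoint from $\Sigma$. We call $K$ \emph{neat} if it lies in the image of
\[\{x\in\widehat\cO_B^\times\mid x\equiv1\bmod\Ip_v\text{ for all }v\in S_0\}.\]

\item Fix $v_0\in S_0$. A field of degree at most $2d$ contains no root of unity $\zeta\neq1$ which is congruent to $1$ modulo a prime of residue characteristic greater than $2d+1$. Hence the units of $E$ of relative norm one which are congruent to $1$ modulo $\Ip_{v_0}$ form an infinite cyclic group. Our $\eps$ is a generator of this group.

\item Fix $\delta\in E^\times$ of trace zero over $F$. A finite place $v$ is \emph{good} if $B$ splits at $v$, $E$ is unramified at $v$, $\delta$ is a unit at $v$, $\cO_{E,v}\subset\cO_{B,v}$, and $K_v$ is the image of $\cO_{B,v}^\times$. The set $S$ always contains the finitely many other places, which we call \emph{bad}. Representations of $K$ and class functions on $K$ are assumed to factor through $K_S=\prod_{v\in S}K_v$.
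\end{enumerate}

\section{Applications to arithmetic groups}\label{sec:applications}

\subsection{Application 1: Kleinian groups}
The main theorem gives a statement about all arithmetic lattices in $\PGL_2(\bbC)$.

\begin{corollary}
Let $\Lambda\subset\PGL_2(\bbC)$ be an arithmetic lattice whose invariant trace field has degree $d$. For any two distinct primes $p$ and $\ell$ there is a finite index subgroup $\Gamma\subseteq\Lambda$ whose congruence tower of level $p^n$ satisfies
\begin{equation*}
 \dim_{\bbF_\ell}H^1(\Gamma_n,\bbF_\ell)\gg[\Lambda:\Gamma_n]^{\frac23-\frac1{3d}} .
\end{equation*}
If $\Lambda$ is a congruence lattice, then $\Gamma$ can be taken to be one.
\end{corollary}

\begin{proof}
If $\Lambda$ is cocompact, intersect it with $\Gamma^*$ and apply Theorem~\ref{thm:main} with $e=d$. Otherwise $d=2$, and we may take $\Gamma\subset\SL_2(\cO_F)$ with cusp groups isomorphic to $\bbZ^2$. The index of $\Gamma_n$ has order $p^{6n}$, and the image of a cusp group in $\Gamma/\Gamma_n$ has $O(p^{2n})$ elements. So $\Gamma_n$ has $\gg p^{4n}$ cusps, and the number of cusps is a lower bound for the first Betti number.
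\end{proof}

\subsection{Application 2: Base change}
Kionke's theorem lifts cohomology growth from a group of fixed points to the whole group. In \cite[Thm.~2]{Kionke} the growth to be lifted comes from discrete series. Theorem~\ref{thm:main} supplies a new starting point, and leads to fields with many complex places.

\begin{corollary}
Let $F'/F$ be a Galois extension of degree $\ell^m$ and let $p\neq\ell$. The norm one group of $B\otimes_FF'$ has a congruence subgroup $\Delta$ whose congruence tower of level $p^n$ satisfies
\begin{equation*}
 \sum_{i\geq1}\dim_{\bbF_\ell}H^i(\Delta_n,\bbF_\ell)\gg[\Delta:\Delta_n]^{\frac{2d-1}{3d\ell^m}} .
\end{equation*}
\end{corollary}

\begin{proof}
Let $\Sigma$ consist of all places above $p$. Choose an ideal $\mathfrak a\subset\cO_F$ prime to $p$ and an integer $c\geq2$ such that $\Gamma^*$ contains the principal congruence subgroup $\Gamma$ of level $\mathfrak ap^c$. Let $\Delta$ be the principal congruence subgroup of the same level in $(\cO_B\otimes_{\cO_F}\cO_{F'})^1$. By strong approximation its $p$-adic closure is uniform of dimension $3d\ell^m$. The Galois group $\Theta$ acts, and $\Delta_n^\Theta=\Gamma_n$. By Theorem~\ref{thm:main}, the hypothesis of \cite[Thm.~1]{Kionke} holds with $r=1$, $\lambda=0$ and $\alpha=(2d-1)/3d$. The conclusion of that theorem is the asserted bound.
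\end{proof}

\section{Uniform pro-$p$ groups and their characters}\label{sec:prop}
In this section we collect what we need about the representations of $P$. Let $\LG_v$ be the lattice of elements of trace zero in $\cO_{B,v}$. For $n\geq2$ the exponential map is a bijection from $p^n\LG_v$ to $P_{v,n}$, and it preserves the normalized Haar measures.

\begin{lemma}\label{lem:dim}
An irreducible representation $\rho$ of $P_{v,2}$ which is non-trivial on $P_{v,n}$ has dimension $\gg p^{e_vn}$.
\end{lemma}

\begin{proof}
Let $m\geq n$ be maximal such that $\rho$ is non-trivial on $P_{v,m}$, and put $h=\lceil m/2\rceil+1$. The logarithm induces an equivariant isomorphism
\[P_{v,h}/P_{v,m+1}\cong p^h\LG_v/p^{m+1}\LG_v.\]
So the restriction of $\rho$ to $P_{v,h}$ contains a character given by a primitive element $\xi$ of the $\bbZ_p$-dual $\LG_v^*$, taken modulo $p^{\lfloor m/2\rfloor}$. The dimension of $\rho$ is at least the size of the orbit of this character.

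For $X\in p^2\LG_v$ we have $e^{\ad X}-1=\ad X\circ u$ with an automorphism $u$ of $\LG_v$. Hence $\exp X$ fixes the character if and only if $\xi\circ\ad X\equiv0$ modulo $p^{\lfloor m/2\rfloor}$. Therefore the orbit has as many elements as the image of the linear map $X\mapsto\xi\circ\ad X$ modulo $p^{\lfloor m/2\rfloor}$.

The centralizer of a non-zero element in $\LG_v\otimes\bbQ$ is an $F_v$-line, so this linear map has rank $2e_v$. The set of primitive $\xi$ is compact. Thus some minor of size $2e_v$ has valuation bounded independently of $\xi$, and the image has $\gg p^{2e_v\lfloor m/2\rfloor}$ elements.
\end{proof}

Let $\gamma\in E\cap P$ be an element of infinite order. For $v\in\Sigma$ let $\LW_v$ be an open subgroup of $E_v\cap p^2\LG_v$ and put $W_v=\exp\LW_v$. We take $\LW_v$ so small that the image of $\gamma W_v$ in $T(F_v)$ is disjoint from its inverse, and that $|t-t^{-1}|_v$ is constant for $t\in\gamma W_v$. Put $\LW=\bigoplus_v\LW_v$ and $W=\prod_vW_v$.

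Two elements of $T(F_v)$ which are conjugate in $G(F_v)$ are equal or inverse to each other. Hence distinct elements of $\gamma W$ are not conjugate. The union $\Omega$ of the $P$-conjugates of $\gamma W$ is compact and open, since the elements of $\gamma W$ are regular. For a character $\chi$ of $W$ we define a class function $f_\chi$ on $P$ by
\begin{equation}\label{eq:fchi}
 f_\chi(k\gamma wk^{-1})=\chi(w)\quad(k\in P,\ w\in W),\qquad f_\chi=0\text{ outside }\Omega .
\end{equation}

\begin{proposition}\label{prop:count}
Assume $e\geq2$, and let $y\in\LW$ be an element all of whose components $y_v$ are non-zero. There are an integer $n_0$ and, for every large $n$, a set $\Xi_n$ of characters of $W$ which are trivial on $\exp y$, with the following property.

For each $\chi\in\Xi_n$ let $\rho_\chi$ be any irreducible representation of $P$ such that $\langle f_\chi,\tr\rho_\chi\rangle\neq0$. Then every $\rho_\chi$ is trivial on $P_{n+n_0}$, and the dimensions of the distinct representations among the $\rho_\chi$ have sum $\gg p^{(2e-1)n}$.
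\end{proposition}

\begin{proof}
Let $Y\subset\LW^*$ be the annihilator of $y$. It is a direct summand of rank $e-1$. If $Y$ annihilated $\LW_v$, then $\LW_v\subset\bbQ_py$, which forces $\Sigma=\{v\}$ and $e=1$. So there is $\xi_0\in Y$ with no zero component. Choose $b$ such that $\xi_{0,v}\notin p^b\LW_v^*$ for all $v$. Let $\Xi_n$ consist of the characters
\[\exp X\longmapsto e^{2\pi i\xi(X)/p^n},\qquad \xi\in\xi_0+p^bY.\]
There are $p^{(n-b)(e-1)}$ of them. Each is trivial on $\exp(p^n\LW)$ and non-trivial on $W_v\cap P_{v,n-b}$ for every $v$.

The map $k\gamma wk^{-1}\mapsto w$ is analytic on the compact open set $\Omega$, hence Lipschitz. So there is $n_0$ such that $f_\chi$ is invariant under $P_{n+n_0}$ for all large $n$ and all $\chi\in\Xi_n$. It follows that $\rho_\chi$ is trivial on $P_{n+n_0}$.

Give $P$ and $W$ volume one and put $\kappa=\vol(\Omega)$. The Jacobian in Weyl's integration formula is constant on $\gamma W$. Hence $\int_\Omega\phi=\kappa\int_W\phi(\gamma w)\,dw$ for every class function $\phi$. Let $\rho$ be irreducible, and let $c(\rho,\chi)$ be the trace of $\rho(\gamma)$ on the $\chi$-eigenspace of $W$ in $\rho$. We obtain
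\begin{equation*}
 \langle f_\chi,\tr\rho\rangle=\kappa\,\overline{c(\rho,\chi)},\qquad
 \sum_\chi|c(\rho,\chi)|^2=\int_W|\tr\rho(\gamma w)|^2\,dw\leq\kappa^{-1}.
\end{equation*}
The first identity shows that $\chi$ occurs in $\rho_\chi$. Writing $\rho_\chi$ as a tensor product over $\Sigma$, we get $\dim\rho_\chi\gg p^{en}$ from Lemma~\ref{lem:dim}.

We now use a classical averaging argument of Burnside. The inequality above holds for all Galois conjugates of $\rho$. The numbers $c(\rho,\chi)$ are cyclotomic integers, and the mean of $|c|^2$ over the conjugates of a non-zero cyclotomic integer $c$ is at least $1$. Hence, for a given $\rho$, at most $\kappa^{-1}$ of the numbers $c(\rho,\chi)$ are non-zero. So there are at least $\kappa|\Xi_n|$ distinct representations among the $\rho_\chi$.
\end{proof}

\section{Analytic torsion of Vign\'eras pairs}\label{sec:torsion}
Let $g$ run through representatives of $G(F)\backslash G(\bbA_f)/K$. The components of $X_K$ are the quotients $\Gamma_g\backslash\bbH^3$ with $\Gamma_g=G(F)\cap gKg^{-1}$. On such a component the bundle attached to $\sigma$ has holonomy $\gamma\mapsto\sigma(g^{-1}\gamma g)$.

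\begin{lemma}\label{lem:neat}
The groups $\Gamma_g$ are torsion-free. An element of $T(F)$ which is $G(F)$-conjugate to an element of some $\Gamma_g$ is a power of $\eps$.
\end{lemma}

\begin{proof}
Let $b\in B^\times$ represent an element of $\Gamma_g$. Then $b=z\,gxg^{-1}$ with $z\in\bbA_f^\times$ and $x\in\widehat\cO_B^\times$ congruent to $1$ at $S_0$. So $\nu(b)=z^2\nu(x)$ has even valuations and is a square at $S_0$. By the choice of $S_0$ it is a square, and we may assume $\nu(b)=1$. Then $z$ is a unit and $z_{v_0}\equiv\pm1$. After a change of sign, $b$ is a unit of norm one in the field $F(b)$ and is congruent to $1$ modulo $\Ip_{v_0}$. Both assertions follow.
\end{proof}

\subsection{Orbital integrals}
We give volume one to $K_v$ and to the maximal compact subgroup of $T(F_v)$. Let $E_v^1$ be the group of elements of norm one in $E_v=E\otimes_FF_v$. For $t\in E_v^1$, $t\neq\pm1$, and $f_v\in C_c^\infty(G(F_v))$ we put
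\begin{gather*}
 x(t)=\frac{t-t^{-1}}{\delta}\in F_v^\times,\qquad D_v(t)=\eta_v(x(t))\,|x(t)|_v,\\
 O_v(t,f_v)=\int_{T(F_v)\backslash G(F_v)}f_v(g^{-1}tg)\,\eta(g)\,dg .
\end{gather*}
Here $|\cdot|_v$ is the normalized absolute value.

\begin{lemma}[Labesse--Langlands]\label{lem:LL}
Let $v$ be a finite place. The function $D_v(t)O_v(t,f_v)$ extends to a locally constant function $\Phi_v$ on $E_v^1$. If $B$ ramifies at $v$, then $\Phi_v(1)=0$. If $v$ is good and $f_v$ is the characteristic function of $K_v$, then $\Phi_v(t)=1$ for all integral $t$.
\end{lemma}

\begin{proof}
Only the pull-back of $f_v$ to the norm one group matters. If $B$ splits at $v$, the first assertion is the existence of endoscopic transfer for $\SL_2$; see \cite[\S2]{LL} or \cite[Ch.~2]{Labesse}. If $B$ ramifies, then $G(F_v)$ is compact and $\eta$ is non-trivial on it. For $t$ near $\pm1$ the factor $f_v(g^{-1}tg)$ does not depend on $g$, so the integral vanishes.

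Let $v$ be good, with residue field of order $q$, and let $n$ be the valuation of $x(t)$. If $v$ is inert in $E$, then $t$ fixes the ball of radius $n$ about the base vertex of the tree, and
\[O_v=1+\sum_{i=1}^n(-1)^i(q+1)q^{i-1}=(-q)^n.\]
If $v$ splits, then $t$ fixes the vertices at distance at most $n$ from an apartment, and $O_v=q^n$. In both cases $D_vO_v=1$.
\end{proof}

Let $f$ be a locally constant class function on $K$, extended by zero to $G(\bbA_f)$. For a product $f=\prod_vf_v$ put $\Phi_f=\prod_{v\in S}\Phi_v$, and extend this definition linearly. The powers of $\eps$ lie in a compact group, so $k\mapsto\Phi_f(\eps^k)$ is a periodic function on $\bbZ$.

Put $L=2\log|\eps_1|$. This is the translation length of $\eps$ on $\bbH^3$, and its rotation is $\omega=\eps_1/\eps_2$. Signed translation length is a homomorphism $T(F)\to\bbR$, and it makes $T(F)$ a cocompact lattice in $\bbR\times T(\bbA_f)$. We write the covolume as $hL$. We now define the function $n_f$ on $\bbZ$ and the numbers $m_f(z)$ by
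\begin{equation}\label{eq:nf}
 n_f(k)=\frac{h}{\delta_1\cdots\delta_d}\,\Phi_f(\eps^k)\prod_{i=3}^d\bigl(\eps_i^k-\eps_i^{-k}\bigr)=\sum_zm_f(z)\,z^k .
\end{equation}
The expansion on the right is finite and unique, and each $z$ in it has the form $\zeta\eps_3^{\pm1}\cdots\eps_d^{\pm1}$. For $f=\tr\sigma$ we write $n_\sigma$ and $m_\sigma$.

Note that $n_f(0)=0$. This is clear if $d>2$. If $d=2$, then $B$ ramifies at a finite place and Lemma~\ref{lem:LL} applies.

\subsection{Closed geodesics}
For $\gamma\in G(F)$ of infinite order put
\begin{equation*}
 \cN_f(\gamma)=\sum_g\eta(g)\sum_{[\gamma']}\len(\gamma_0')\,f(g^{-1}\gamma'g).
\end{equation*}
The inner sum runs over the conjugacy classes of $\Gamma_g$ which lie in the $G(F)$-class of $\gamma$. The element $\gamma_0'$ generates the centralizer of $\gamma'$ in $\Gamma_g$, and $\len$ is the translation length.

\begin{proposition}\label{prop:geodesics}
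We have $\cN_f(\gamma)=0$ unless $\gamma$ is conjugate to a power of $\eps$. For $k\neq0$,
\begin{equation*}
 \cN_f(\eps^k)=L\,|\eps_1^k-\eps_1^{-k}|^2\,n_f(k).
\end{equation*}
In particular, $n_f$ is an even function.
\end{proposition}

\begin{proof}
The centralizer of $\gamma$ is the torus $T'$ of a quadratic field $E'\subset B$. The pairs $(g,[\gamma'])$ correspond to the double cosets $T'(F)yK$ in $G(\bbA_f)$ with $y^{-1}\gamma y\in K$. Under this correspondence $\len(\gamma_0')$ is the covolume of $T'(F)\cap yKy^{-1}$ in $\bbR$. Therefore
\begin{equation*}
 \cN_f(\gamma)=\int_{T'(F)\backslash(\bbR\times G(\bbA_f))}f(y^{-1}\gamma y)\,\eta(y)\,dy .
\end{equation*}
We integrate first over the compact group $T'(F)\backslash(\bbR\times T'(\bbA_f))$. The result is zero unless $\eta$ is trivial on $T'(\bbA_f)$. In that case $\eta$ is trivial on all idelic norms from $E'$, because $E'$ is totally imaginary. By class field theory $E'\cong E$, and by Skolem--Noether we may assume $E'=E$. Lemma~\ref{lem:neat} now gives the first assertion.

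For $\gamma=\eps^k$ and a product function $f$ we obtain $\cN_f(\gamma)=hL\prod_{v<\infty}O_v(\gamma,f_v)$. The product of $D_v(\gamma)$ over all places is $1$. At a real place $\eta_v$ is the sign character, so $D_v(\gamma)$ is the image of $x(\gamma)$ in $\bbR$. With Lemma~\ref{lem:LL} we find
\begin{equation*}
 \prod_{v<\infty}O_v(\gamma,f_v)=\Phi_f(\gamma)\prod_{v\mid\infty}D_v(\gamma)
 =\Phi_f(\gamma)\prod_{i=1}^d\frac{\eps_i^k-\eps_i^{-k}}{\delta_i}.
\end{equation*}
The numerators with $i=1,2$ have product $|\eps_1^k-\eps_1^{-k}|^2$, and the formula follows. Finally, $\eps^k$ and $\eps^{-k}$ are conjugate in $G(F)$, so $n_f$ is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
We use the Selberg trace formula for a closed oriented hyperbolic $3$-manifold with a flat unitary bundle $\sigma$ (see \cite{Fried}). Put $\phi_t(u)=(4\pi t)^{-1/2}e^{-u^2/4t}$. Then
\begin{align*}
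 \Tr e^{-t\Delta_0}&=I_0(t)+e^{-t}\sum_{[\gamma]\neq1}\frac{\len(\gamma_0)\tr\sigma(\gamma)}{|\lambda_\gamma-\lambda_\gamma^{-1}|^2}\,\phi_t(\len\gamma),\\
 \Tr e^{-t\Delta_1}-\Tr e^{-t\Delta_0}&=I_1(t)+\sum_{[\gamma]\neq1}\frac{\len(\gamma_0)\tr\sigma(\gamma)}{|\lambda_\gamma-\lambda_\gamma^{-1}|^2}\,2\cos\theta_\gamma\;\phi_t(\len\gamma).
\end{align*}
Here $\lambda_\gamma^{\pm1}$ are the eigenvalues of a lift of $\gamma$ to $\SL_2(\bbC)$, and $\theta_\gamma$ is the angle of rotation. The terms $I_0$ and $I_1$ are universal functions of $t$ times $\dim\sigma$ times the volume.

Let $\Theta_0(t)$ and $\Theta_1(t)$ be the left-hand sides for $X_K^+$ minus those for $X_K^-$. The terms $I_0$ and $I_1$ cancel, since the halves have equal volume. The remaining terms are given by Proposition~\ref{prop:geodesics}, and the Weyl denominators cancel. As $n_\sigma$ is even and vanishes at $0$, we get
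\begin{align*}
 \Theta_0(t)&=\tfrac12e^{-t}\sum_{k\in\bbZ}n_\sigma(k)\,L\,\phi_t(kL),\\
 \Theta_1(t)&=\tfrac12\sum_{k\in\bbZ}n_\sigma(k)\,(\omega^k+\omega^{-k})\,L\,\phi_t(kL).
\end{align*}

For $|z|=1$ let $\vartheta_z(t)=\sum e^{-tr^2}$, summed over the real numbers $r$ with $e^{irL}=z$. This is the heat trace of a circle of length $L$ with holonomy $z$. Poisson summation gives $\sum_kz^kL\phi_t(kL)=\vartheta_z(t)$, and hence
\begin{equation}\label{eq:heat}
 \Theta_0=\tfrac12e^{-t}\sum_zm_\sigma(z)\,\vartheta_z,\qquad
 \Theta_1=\tfrac12\sum_zm_\sigma(z)\,\bigl(\vartheta_{z\omega}+\vartheta_{z/\omega}\bigr).
\end{equation}

We have $m_\sigma(z)=m_\sigma(z^{-1})$. So for $r>0$ the coefficient of $e^{-t(1+r^2)}$ in $\Theta_0$ is $m_\sigma(e^{irL})$. This coefficient is a difference of two eigenvalue multiplicities. Thus $m_\sigma$ takes integer values.

Since $E$ is generic, $z\omega^{\pm1}\neq1$ for all $z$ in \eqref{eq:heat}. So neither sum has a constant term. For $u\geq0$, the zeta-regularized product of the numbers $u^2+r^2$ with $e^{irL}=z$ is $2\cosh(uL)-z-z^{-1}$, provided that none of these numbers is zero. We take Mellin transforms in \eqref{eq:heat} and use this with $u=1$ and $u=0$. We find that the difference between the two halves is
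\begin{align*}
 &\tfrac12\sum_zm_\sigma(z)\log\bigl(2\cosh L-z-z^{-1}\bigr)&&\text{for }\log{\det}'\Delta_0,\\
 &\sum_zm_\sigma(z)\log\bigl|z+z^{-1}-\omega-\omega^{-1}\bigr|&&\text{for }\log{\det}'\Delta_1-\log{\det}'\Delta_0 .
\end{align*}
Now $\log\tau^2=(\log{\det}'\Delta_1-\log{\det}'\Delta_0)-2\log{\det}'\Delta_0$ and $e^L=\eps_1\eps_2$. The theorem follows.
\end{proof}

\subsection{From torsion to Hecke eigenclasses}
Assume that $E$ is generic. Then each $R(z)$ above is a non-zero real algebraic number, and we can define a linear functional on class functions by
\begin{equation*}
 \cL(f)=\sum_zm_f(z)\,\val R(z)\in\bbC .
\end{equation*}

Realize $\sigma$ over a cyclotomic field, and let $A$ be the ring of elements of this field which are integral at $\Il$ and at its complex conjugate $\bar\Il$. It is a principal ideal domain and it is stable under complex conjugation. Let $V$ be a $K$-stable $A$-lattice in $\sigma$.

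\begin{proposition}\label{prop:valuation}
If $\cL(\tr\sigma)\neq0$, then $H^*(X_K,V/\Il V)_{\dih}$ or $H^*(X_K,V/\bar\Il V)_{\dih}$ is non-zero.
\end{proposition}

\begin{proof}
Suppose that both spaces vanish, and put
\[H=H^*(X_K,V/\Il V)\oplus H^*(X_K,V/\bar\Il V).\]
The operators $T_v^2$, for $v\notin S$ inert in $E$, generate a finite commutative ring of endomorphisms of $H$. Let $\pi_1,\dots,\pi_m$ be its primitive idempotents. By assumption, for each $i$ some $T_{v_i}^2$ is not nilpotent on $\pi_iH$. It is then invertible there.

Lift each $\pi_i$ to a polynomial $\tilde\pi_i$ in the $T_v^2$ with integer coefficients, and put $U=\sum_i\tilde\pi_iT_{v_i}$. This operator is invertible on $H$, and it exchanges $X_K^+$ and $X_K^-$. It is self-adjoint on differential forms, because the double coset of $\diag(\varpi_v,1)$ in $\PGL_2(F_v)$ is its own inverse.

The group $H^i(X_K,V)/\Il$ embeds into $H^i(X_K,V/\Il V)$, and likewise for $\bar\Il$. By Nakayama's lemma $U$ is an automorphism of $H^i(X_K,V)$. So it gives isomorphisms
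\begin{equation*}
 H^i(X_K^+,V)\longrightarrow H^i(X_K^-,V)\quad\text{and}\quad H^i(X_K^-,V)\longrightarrow H^i(X_K^+,V).
\end{equation*}

Let $a_i^\pm\in A$ generate the order ideal of the torsion submodule of $H^i(X_K^\pm,V)$. Choose an $A$-basis of the torsion-free quotient, and let $Q_i^\pm$ be the Gram matrix of the harmonic representatives. The Cheeger--M\"uller theorem \cite{Cheeger,Mueller} says that analytic torsion equals Reidemeister torsion. Computing the latter by elementary divisors over $A$, as is done over $\bbZ$ in \cite[\S2]{BV}, we get
\begin{equation}\label{eq:CM}
 \tau(X_K^\pm,\sigma)^2=|u^\pm|^2\prod_{i=0}^3\Bigl(\frac{|a_i^\pm|^2}{\det Q_i^\pm}\Bigr)^{(-1)^i}\qquad\text{with }u^\pm\in A^\times .
\end{equation}
The Gram determinant of $V$ itself does not appear, since the Euler characteristic is zero.

The isomorphisms above show that $a_i^+/a_i^-\in A^\times$. Let $C$ and $C'$ be their matrices in the chosen bases; both are invertible over $A$. Self-adjointness of $U$ gives $C^{t}Q_i^-=Q_i^+\overline{C'}$. Hence $\det Q_i^+/\det Q_i^-\in A^\times$. By \eqref{eq:CM} the left-hand side in Theorem~\ref{thm:torsion} is a unit of $A$. The right-hand side is $\pm\prod_zR(z)^{m_\sigma(z)}$. Taking valuations, we obtain $\cL(\tr\sigma)=0$.
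\end{proof}

\section{Proof of the main result}\label{sec:proof}
The product in Theorem~\ref{thm:torsion} has exponents of both signs, so we must rule out cancellation at $\Il$. This is done by the next lemma. Let $\mu_N$ be the group of $N$-th roots of unity.

\begin{lemma}\label{lem:nonzero}
Assume that $E$ is generic and that $\eps^{2j}-1$ is prime to $\ell$. There are a positive multiple $k_0$ of $j$ and an integer $M_0\geq1$ such that, for every positive multiple $N$ of $M_0$,
\begin{equation*}
 Z:=\sum_{s\in\{\pm1\}^d}\sgn(s)\sum_{\zeta\in\mu_N}\zeta^{-k_0}\val(1-\zeta\eps^s)\neq0 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\beta_i$ be the root of unity of order prime to $\ell$ which is congruent to $\eps_i$ modulo $\Il$. Write $\eps^s=\beta^sy_s$ with $\beta^s=\prod_i\beta_i^{s_i}$. Then $y_s\equiv1$ modulo $\Il$, and $y_s$ is not a root of unity.

We take for $k_0$ the product of $j$ with a large power of $\ell$. Let $\ell^a$ be the exact power of $\ell$ which divides $k_0$. We may assume that $\val(1-y_s)>1/\varphi(\ell^{a+1})$ for all $s$, where $\varphi$ is Euler's function. Let $M_0$ be the product of $\ell^{a+1}$ and the orders of the $\beta_i$.

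The number $\val(1-\zeta\eps^s)$ is zero unless $\zeta=\xi/\beta^s$ with $\xi$ of $\ell$-power order. So the inner sum is
\begin{equation*}
 (\beta^s)^{k_0}\sum_\xi\xi^{-k_0}\val(1-\xi y_s),
\end{equation*}
where $\xi$ runs over the $\ell$-primary part of $\mu_N$. The terms with $\xi\in\mu_{\ell^a}$ add up to $\val(1-y_s^{\ell^a})$. If $\xi$ has order $\ell^i$ with $i>a$, then $\val(1-\xi y_s)=1/\varphi(\ell^i)$. The sum of $\xi^{-k_0}$ over these $\xi$ is $-\ell^a$ for $i=a+1$ and $0$ for $i>a+1$. Hence
\begin{equation*}
 Z=\sum_s\sgn(s)\,(\beta^s)^{k_0}\Bigl(\val\bigl(1-y_s^{\ell^a}\bigr)-\frac1{\ell-1}\Bigr),
\end{equation*}
independently of $N$.

Since $y_s$ is not a root of unity, $\val(1-y_s^{\ell^a})=a+O(1)$ as $a$ tends to infinity. Therefore
\begin{equation*}
 Z=a\prod_{i=1}^d\bigl(\beta_i^{k_0}-\beta_i^{-k_0}\bigr)+O(1).
\end{equation*}
By assumption $\beta_i^{2j}\neq1$, and so $\beta_i^{2k_0}\neq1$. The product is thus non-zero, and it takes only finitely many values as $a$ varies. It follows that $Z\neq0$ for large $a$.
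\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dihedral}]
Take $k_0$ and $M_0$ from Lemma~\ref{lem:nonzero} and put $\gamma=\eps^{k_0}\in K$. Replacing $j$ by a multiple is not needed here: if $\gamma$ lies in $-P_{v,2}$ for some $v\in\Sigma$, we replace its $v$-component by its negative when we apply Section~\ref{sec:prop}. This does not change its image in $G$.

\emph{Step 1: The test functions.}
Let $S_1$ be the set of bad places; it contains $\Sigma$. For $v\in S_1$ choose a compact open subgroup $W_v\subset E_v^1$ so small that
\begin{enumerate}
\item $W_v$ maps injectively into $K_v\cap T(F_v)$,
\item the image of $\gamma W_v$ in $T(F_v)$ is disjoint from its inverse, and
\item $D_v$ is constant on $\gamma W_v$.
\end{enumerate}
For $v\in\Sigma$ we take $W_v$ of the form used in Section~\ref{sec:prop}. Let $M>2k_0$ be a multiple of $M_0$ such that $\eps^M\in W_v$ for all $v\in S_1$.

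We need one more place. By Schinzel's theorem on primitive divisors \cite{Schinzel}, for every sufficiently large $N$ there is a prime of $E$ modulo which $\eps^2$ has order exactly $N$. So we can find a multiple $N$ of $M$ for which this prime lies above a good place $r$. Let $W_r\subset T(F_r)$ be the subgroup of classes of those $y\in E_r^\times$ for which $y/y'\equiv1$ modulo $\Ip_r$, where $y'$ is the conjugate of $y$. Then $W_r\subset K_r$, and $\eps$ has order $N$ modulo $W_r$. As $N>2k_0$, the set $\gamma W_r$ is disjoint from its inverse. Moreover, $D_r(\eps^k)=1$ for $k\equiv k_0\bmod N$, because $x(\eps^k)$ is then a unit at $r$.

Put $S=S_1\cup\{r\}$. For $v\in S\setminus\Sigma$ let $f_v$ be the characteristic function of the union of the $K_v$-conjugates of $\gamma W_v$. Apply Proposition~\ref{prop:count} with $y=\log\eps^M$. For $\chi\in\Xi_n$ we consider the class function
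\begin{equation*}
 f=f_\chi\cdot\prod_{v\in S\setminus\Sigma}f_v
\end{equation*}
on $K$, with $f_\chi$ as in \eqref{eq:fchi}. Let $J\subseteq K^\Sigma$ be an open normal subgroup, maximal outside $S$, under which all the $f_v$ are invariant. It does not depend on $n$ or $\chi$.

\emph{Step 2: We show that $\cL(f)\neq0$.}
The orbital integral $O_r(\eps^k,f_r)$ vanishes unless $k\equiv\pm k_0\bmod N$. Let $k\equiv k_0\bmod N$. Then $\eps^k\in\gamma W_v$ for all $v\in S$. If $g^{-1}\eps^kg$ is $K_v$-conjugate to an element of $\gamma W_v$, then this element is $\eps^k$, and so $g\in T(F_v)K_v$. The character $\eta$ is trivial on this set, and $\chi(\eps^{k-k_0})=1$. Hence the product of the orbital integrals over $S$ is a positive constant. The factors $D_v(\eps^k)$ are non-zero constants as well.

Since $n_f$ is even, \eqref{eq:nf} gives $n_f(k)=n_+(k)+n_+(-k)$, where
\begin{equation*}
 n_+(k)=\frac cN\sum_{\zeta\in\mu_N}\zeta^{k-k_0}\prod_{i=3}^d\bigl(\eps_i^k-\eps_i^{-k}\bigr)
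\end{equation*}
with a constant $c\neq0$. We expand the product and use $R(z)=R(z^{-1})$ and \eqref{eq:R}. The result is
\begin{equation*}
 \cL(f)=-\frac{2c}N\sum_{s\in\{\pm1\}^d}\sgn(s)\sum_{\zeta\in\mu_N}\zeta^{-k_0}\val(1-\zeta\eps^s).
\end{equation*}
This is non-zero by Lemma~\ref{lem:nonzero}.

\emph{Step 3: Counting.}
Expand $f$ in irreducible characters of $K$. By Step~2 there is an irreducible $\sigma$ with $\langle f,\tr\sigma\rangle\neq0$ and $\cL(\tr\sigma)\neq0$. Write $\sigma=\sigma'\otimes\rho_\chi$ according to $K=K^\Sigma\times P$. Then $\sigma'$ is trivial on $J$ and $\langle f_\chi,\tr\rho_\chi\rangle\neq0$. By Proposition~\ref{prop:count}, $\sigma$ is trivial on $K'=J\times P_{n+n_0}$.

By Proposition~\ref{prop:valuation} we have $H^*(X_K,\overline V)_{\dih}\neq0$ for $\overline V=V/\Il V$ or for $\overline V=V/\bar\Il V$. The Hochschild--Serre spectral sequence
\begin{equation*}
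 H^a\bigl(K/K',\,H^b(X_{K'},\bbF_\ell)\otimes\overline V\bigr)\Longrightarrow H^{a+b}(X_K,\overline V)
\end{equation*}
commutes with the operators $T_v$ for $v\notin S$. Passing to the dihedral part is exact, since it is localization at a maximal ideal. The group $P/P_{n+n_0}$ is normal in $K/K'$ and has order prime to $\ell$. We conclude that
\begin{equation*}
 \bigl(H^*(X_{K'},\bbF_\ell)_{\dih}\otimes\overline V\bigr)^P\neq0 .
\end{equation*}

Reduction modulo $\Il$ is a dimension-preserving bijection on the irreducible representations of $P$. As a representation of $P$, the module $V/\Il V$ is a multiple of the reduction of $\rho_\chi$. The module $V/\bar\Il V$, with its scalars twisted by complex conjugation, is a multiple of the reduction of the dual $\rho_\chi^\vee$. So for every $\chi\in\Xi_n$ the reduction of $\rho_\chi$ or of $\rho_\chi^\vee$ occurs in $H^*(X_{K'},\overline\bbF_\ell)_{\dih}$. Proposition~\ref{prop:count} shows that this space has dimension $\gg p^{(2e-1)n}$.

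By strong approximation the components of $X_{J\times P_n}$ are indexed by the quotient of $\bbA_f^\times$ by the totally positive elements of $F$, the squares and $\nu(J)$. This set does not depend on $n$. Hence degrees $0$ and $3$ contribute a bounded amount. The dihedral parts in degrees $1$ and $2$ have equal dimension, because $T_v$ is self-adjoint for Poincar\'e duality. This proves the theorem.
\end{proof}

It remains to find a field $E$ which is adapted to a given prime $\ell$.

\begin{lemma}\label{lem:exE}
Let $\ell\neq p$, and choose $S_0$ prime to $p\ell$. There are a generic field $E\subset B$, a neat group $K=K^\Sigma\times P$ on which $\eta$ is trivial, and an integer $j\geq1$, such that $\eps^j\in K$ and $\eps^{2j}-1$ is prime to $\ell$.
\end{lemma}

\begin{proof}
Choose a prime number $q\geq5$ which splits completely in $F$ and is prime to $p$, $\ell$, $S_0$ and the discriminant of $B$. By strong approximation there is $\gamma_0\in\cO_B^1$ with the following properties.
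\begin{enumerate}
\item $\gamma_0\in P$, and $\gamma_0\equiv1\bmod\Ip_v$ for $v\in S_0$.
\item The reduced characteristic polynomial of $\gamma_0$ is separable modulo every place above $\ell$.
\item It is separable modulo every place above $q$, and irreducible modulo exactly one of them.
\end{enumerate}
These are non-empty open conditions. For (2), note that $\cO_{B,v}^1$ contains an element of order $|\cO_F/\Ip_v|+1$, lying in an unramified quadratic subfield.

Put $E=F(\gamma_0)$. By (1) we have $\gamma_0=\eps^{\pm j}$ with $j\geq1$. By (2) the number $\eps^{2j}-1$ is prime to $\ell$.

By (3), a Frobenius element at $q$ inverts exactly one of $\eps_1,\dots,\eps_d$, say $\eps_i$, and fixes the others. It therefore multiplies $\eps^s$ by $\eps_i^{\mp2}$. As $\eps_i$ has infinite order, $\eps^s$ is not a root of unity. So $E$ is generic.

For $v\notin\Sigma$ let $K_v$ be the kernel of $\eta$ in the $v$-component of the largest neat subgroup. Then $K=K^\Sigma\times P$ contains $\gamma_0$ and has the required properties.
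\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:dihedral} to the data of Lemma~\ref{lem:exE}. By weak approximation we can represent the components of $X_{J\times P}$ by elements $g_1,\dots,g_m$ which are trivial at $\Sigma$. As we have seen, the same elements represent the components of $X_{J\times P_n}$ for every $n$. The fundamental groups of these components are
\begin{equation*}
 \Gamma_{i,n}=G(F)\cap\bigl(g_iJg_i^{-1}\times P_n\bigr),\qquad 1\leq i\leq m .
\end{equation*}
Hence $\max_i\dim H^1(\Gamma_{i,n},\bbF_\ell)\gg p^{(2e-1)n}$.

Let $\Gamma^*\subseteq\cO_B^1\cap P$ be a congruence subgroup whose image lies in all the groups $\Gamma_{i,2}$, and let $\Gamma\subseteq\Gamma^*$ have finite index. Then $\Gamma_n$ is a subgroup of $\Gamma_{i,n}$ of index at most $[\Gamma_{i,2}:\Gamma]$. A homomorphism $\Gamma_{i,n}\to\bbF_\ell$ which vanishes on $\Gamma_n$ is a function on the set of cosets. So the kernel of the restriction map
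\[H^1(\Gamma_{i,n},\bbF_\ell)\longrightarrow H^1(\Gamma_n,\bbF_\ell)\]
has bounded dimension. This gives the first inequality. The second follows from $[\Gamma:\Gamma_n]\leq[P:P_n]=p^{3e(n-2)}$.
\end{proof}

\section{Cohomology with rational coefficients}\label{sec:rational}
Theorem~\ref{thm:main} holds for every $\ell\neq p$, but the group $\Gamma^*$ depends on $\ell$. We therefore cannot pass to characteristic zero. With non-trivial coefficients the growth can be seen to consist entirely of torsion.

Let $V$ be an $\cO_B^1$-stable lattice in a non-zero $\bbQ$-rational representation of the norm one group of $B$. We call $V$ \emph{acyclic} if $H_*(\Gamma,V\otimes\bbQ)=0$ for all finite index subgroups $\Gamma$. Such lattices exist for every $B$; see \cite[\S8]{BV}.

\begin{corollary}
Let $V$ be acyclic, let $\ell\neq p$ and assume $e\geq2$. There is a congruence subgroup $\Gamma\subseteq\cO_B^1$ such that the finite groups $H_1(\Gamma_n,V)$ have $\ell$-rank $\gg[\Gamma:\Gamma_n]^{\frac23-\frac1{3e}}$.
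\end{corollary}

\begin{proof}
Take a congruence subgroup $\Gamma\subseteq\Gamma^*$ which acts trivially on $V/\ell V$. In the exact sequence
\begin{equation*}
 0\longrightarrow H_1(\Gamma_n,V)/\ell\longrightarrow H_1(\Gamma_n,V/\ell V)\longrightarrow H_0(\Gamma_n,V)[\ell]\longrightarrow0
\end{equation*}
the last term has dimension at most the rank of $V$. The middle term is a direct sum of copies of $H_1(\Gamma_n,\bbF_\ell)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The classes of Theorem~\ref{thm:dihedral} are not reductions of dihedral classes in characteristic zero. By \cite{LL}, such a class comes from an algebraic Hecke character of $E$, and its infinity type would force some $\eps^s$ to be a root of unity. So each of our eigensystems either occurs in the torsion of the integral cohomology, or is the reduction of a characteristic zero eigensystem which is not induced from $E$.

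For a field $F$ with no proper subfield other than $\bbQ$ and of large degree, we know no source of that many classes in characteristic zero. This suggests that, contrary to the expectation in \cite[\S5]{Kionke}, the growth is mostly torsion even for trivial coefficients. A proof would need upper bounds for the rational Betti numbers which are much stronger than those of \cite{CE09}.
\end{remark}

\end{document}
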